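\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title[The $\sigma_k$-Loewner--Nirenberg problem]
{Pogorelov type estimates for the $\sigma_k$-Loewner--Nirenberg problem and a related nonexistence theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove interior $C^2$ estimates for the $\sigma_k$-Loewner--Nirenberg problem on convex domains, by means of a concavity inequality at the smallest eigenvalue of the Hessian. The viscosity solution is real analytic on every bounded convex domain, which answers a question of Li--Nguyen. We also determine all unbounded convex domains on which it is singular. In the other direction, we construct in each dimension $n\ge3$ a closed manifold with negative definite Schouten tensor whose conformal class contains no $C^2$ metric of constant $\sigma_k$-curvature, for any $2\le k\le n$. Thus the $\sigma_k$-Yamabe problem in the negative cone has no classical solution in general.

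{\em Mathematics Subject Classification:} Primary 35J60, Secondary 35B45, 53C18.

{\em Keywords:} Pogorelov type estimates, Loewner--Nirenberg problem, $\sigma_k$-Yamabe problem.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a domain, $n\ge3$ and $2\le k\le n$. This paper concerns second derivative estimates for the $\sigma_k$-Loewner--Nirenberg problem
\begin{equation}\label{Eq}
\left\{
\begin{aligned}
&\sigma_k(W[w])=\tbinom nk,\quad \lambda(W[w])\in\Gamma_k,\quad w>0 &&\text{in }\Omega,\\
&w=0&&\text{on }\partial\Omega,
\end{aligned}
\right.
\end{equation}
where $\Gamma_k$ is the G{\aa}rding cone and
\[
W[w]=|Dw|^2I-2wD^2w .
\]
If $A_g=\frac1{n-2}\big(\mathrm{Ric}_g-\frac{R_g}{2(n-1)}g\big)$ is the Schouten tensor of $g=w^{-2}|dx|^2$, then $W[w]=-2g^{-1}A_g$. So \eqref{Eq} asks for a conformal metric that blows up at $\partial\Omega$ and has the $\sigma_k$-curvature of hyperbolic space.

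The case $k=1$ goes back to Loewner--Nirenberg \cite{LN74}. The Schouten tensor problem was studied perturbatively by Mazzeo--Pacard \cite{MP}. When the Schouten tensor is replaced by the Ricci tensor, smooth solutions were found by Guan \cite{Guan} and Gursky--Streets--Warren \cite{GSW}. For \eqref{Eq} itself, Gonz\'alez--Li--Nguyen \cite{GLN} obtained a unique, locally Lipschitz, viscosity solution on every bounded smooth domain.

This solution need not be classical. The gradient term has the wrong sign for the usual $C^2$ estimate, and local estimates fail \cite{STW}. Li--Nguyen \cite{LN} showed that the solution on an annulus is not differentiable. Li--Nguyen--Xiong \cite{LNX} proved the same whenever $\partial\Omega$ is disconnected, and they also proved smoothness near the boundary. The following question was raised in \cite{LN}.

\begin{problem}\label{P1}
Is the viscosity solution of \eqref{Eq} smooth when $\Omega$ is a smooth strictly convex domain?
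\end{problem}

We answer it for all convex domains. A convex domain $\Omega\ne\R^n$ can be written, after a rotation, as
\begin{equation}\label{split}
\Omega=D\times\R^{n-m},\qquad 1\le m\le n,
\end{equation}
where $D\subset\R^m$ is convex and contains no line. By the solution on $\Omega$ we mean the limit of the solutions on an exhaustion by bounded smooth convex domains. When $\Omega$ is bounded, this is the only viscosity solution of \eqref{Eq}.

\begin{theorem}\label{main1}
Let $n\ge3$, $2\le k\le n$, and let $w$ be the solution of \eqref{Eq} on the convex domain \eqref{split}. Then $w$ is concave, belongs to $C^{1,\frac1{2k-1}}_{\rm loc}(\Omega)$, is smooth where $Dw\neq0$, and satisfies there
\begin{equation}\label{Pog}
w\,|Dw|^{2k-2}\,\|D^2w\|\le\frac n{2k}.
\end{equation}
If $D$ is bounded and $m<k$, then $w\notin C^2(\Omega)$. In all other cases $w$ is real analytic in $\Omega$. In particular, on every bounded convex domain $w$ is real analytic, and moreover $D^2w<0$ there.
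\end{theorem}

Here $\|\cdot\|$ is the operator norm. No smoothness or strict convexity of $\partial\Omega$ is assumed.

The same difficulty appeared earlier on closed manifolds. Gursky--Viaclovsky \cite{GV} solved the $\sigma_k$-Yamabe problem in the negative cone for the modified Schouten tensors $A^t$ with $t<1$. For the Schouten tensor itself, $t=1$, their $C^1$ estimate holds but the $C^2$ estimate was left open. Lipschitz viscosity solutions were later obtained in \cite{LN}.

\begin{problem}\label{P2}
Let $(M^n,g_0)$ be closed, with $\lambda(-g_0^{-1}A_{g_0})\in\Gamma_k$ and $k\ge2$. Is $g_0$ conformal to a smooth metric of constant $\sigma_k$-curvature?
\end{problem}

The singular examples quoted above are local or have a boundary, so they leave open whether a global admissible metric on a closed manifold forces regularity. We show that it does not. To our knowledge, neither problem had been settled before.

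\begin{theorem}\label{main2}
For every $n\ge3$ there is a smooth closed Riemannian manifold $(M^n,g_0)$ with negative definite Schouten tensor such that, for each $2\le k\le n$, no $C^2$ metric $g$ conformal to $g_0$ has $\sigma_k(g^{-1}A_g)$ constant.
\end{theorem}

Our approach to Theorem \ref{main1} resembles Tu's Pogorelov estimate for the $(n-1)$-Hessian equation \cite{Tu}, which builds on \cite{RW,LT,Zhang}; see \cite{Yan} for later developments. There the Hessian of the operator is combined with the term $2\sum F^{ii}\xi_i^2/(\lambda_1-\lambda_i)$, which comes from differentiating an extreme eigenvalue. A concavity inequality for this combination is then used with the test function $\ln\lambda_1+\beta\ln(-u)+\frac12|x|^2$.

For \eqref{Eq}, the gradient term defeats this argument at the largest eigenvalue. We work at the other end of the spectrum, where that term is harmless. The equation then turns a lower bound for the small eigenvalues into an upper bound for the largest one. The inequality we need is the following.

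\begin{lemma}\label{key}
Let $f^k$ be a symmetric polynomial with nonnegative coefficients, and let $\lambda_1\ge\dots\ge\lambda_n\ge0$ with $f(\lambda)>0$. Fix $m$ and put $\mathcal I=\{p:\lambda_p>\lambda_m\}$. If $\xi\in\R^n$ and $\xi_i=0$ whenever $\lambda_i=0$, then
\begin{equation}\label{Q}
Q(\xi):=\sum_{i,j}f_{ij}\xi_i\xi_j+2\sum_{p\in\mathcal I}\frac{f_p\xi_p^2}{\lambda_p-\lambda_m}
\ \ge\ -\sum_{i\notin\mathcal I,\ \lambda_i>0}\frac{f_i\xi_i^2}{\lambda_i}.
\end{equation}
\end{lemma}

\begin{remark}
The form $Q$ is analogous to the one in \cite{Tu}. At this end of the spectrum the inequality is elementary, and it is a form of the well-known inverse convexity of $\sigma_k$; see \cite{Urbas,And}. The concavity of $w$ is proved by the envelope method of Alvarez--Lasry--Lions \cite{ALL}; for $k=1$ see Han--Shen \cite{HS}. Lemma \ref{diff}(ii) is a constant rank statement of the kind proved in \cite{C-G-M,BG}, in the viscosity form of \cite{BIS}. The main point is Lemma \ref{diff}(i). Its constants do not depend on $D^2w$, so it remains useful on the set $\{Dw=0\}$, where \eqref{Pog} gives no information.
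\end{remark}

Section 2 collects preliminaries. In Section 3 we prove Lemma \ref{key} and the concavity of solutions. Theorem \ref{main1} is proved in Section 4 and Theorem \ref{main2} in Section 5.

\section{Preliminaries}

Let $\sigma_k$ be the $k$-th elementary symmetric function and
\[
\Gamma_k=\{\lambda\in\R^n:\sigma_j(\lambda)>0,\ 1\le j\le k\}.
\]
We apply both notions to symmetric matrices through their eigenvalues. For $\tau\in[\frac12,1]$ put
\[
M_\tau=\tau M+(1-\tau)\frac{\operatorname{tr}M}{n}I,\qquad
\Gamma^\tau=\{M:M_\tau\in\Gamma_k\},
\]
\[
F_\tau(M)=\Big(\sigma_k(M_\tau)\big/\tbinom nk\Big)^{1/k}.
\]
We usually write $F_\tau(M)=F(M)=f(\lambda(M))$, $F^{ij}=\partial F/\partial M_{ij}$ and $\cF=\sum_iF^{ii}$. Note that $f^k$ is a polynomial with nonnegative coefficients.

\begin{proposition}\label{sigma}
On $\Gamma^\tau$ the function $F_\tau$ is elliptic, concave and homogeneous of degree one, and $F_\tau(I)=1$. Also $\Gamma^1\subset\Gamma^\tau$, and $F_\tau\ge F_1$ on $\Gamma^1$. If $\lambda_1\ge\dots\ge\lambda_n\ge0$ and $f(\lambda)=1$, then
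\begin{enumerate}
\item $\sigma_k(\lambda)\le\tau^{-k}\binom nk$ and $(1-\tau)\sigma_1(\lambda)\le n$;
\item $f_k\ge c_0\cF$, where $c_0=\big(k\binom nk\big)^{-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first assertions follow from the concavity of $\sigma_k^{1/k}$ and Maclaurin's inequality; see \cite{CNS}. Let $\tilde\lambda=\lambda_\tau$. Then $\tilde\lambda_i\ge\tau\lambda_i$ and $\tilde\lambda_i\ge(1-\tau)\sigma_1(\lambda)/n$, which gives (1).

For (2), put $g_i=\partial_i\sigma_k(\tilde\lambda)$. We have $g_k\ge\tilde\lambda_1\cdots\tilde\lambda_{k-1}\ge c_0\sum g_j$. Since $f_i$ is proportional to $\tau g_i+\frac{1-\tau}n\sum g_j$ and $c_0\le\frac1n$, (2) follows.
\end{proof}

We approximate \eqref{Eq}, which is the case $\tau=1$, by
\begin{equation}\label{Eqt}
F_\tau(W[w])=1,\qquad W[w]\in\Gamma^\tau,\qquad w>0.
\end{equation}
This equation is invariant under M\"obius transformations, acting on $w^{-2}|dx|^2$ by pull-back. It is solved by the following functions, wherever they are positive:
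\begin{equation}\label{models}
\pm\frac{r^2-|x-z|^2}{2r},\qquad e\cdot(x-z)\quad(|e|=1).
\end{equation}

Let $\mathcal K_\tau=\{M\in\Gamma^\tau:F_\tau(M)\ge1\}$. A positive continuous function $w$ is an \emph{upper solution} if $W[\varphi]\in\mathcal K_\tau$ at every point where a $C^2$ function $\varphi$ touches $w$ from below. It is a \emph{lower solution} if $W[\varphi]\notin\operatorname{int}\mathcal K_\tau$ at every point where $\varphi$ touches $w$ from above. A viscosity solution is both.

\begin{proposition}\label{known}
Let $G\subset\R^n$ be a bounded domain and $\tau\in[\frac12,1]$.
\begin{enumerate}
\item Let $u,v\in C(\overline G)$ be a lower and an upper solution in $G$, respectively. If $v>0$ on $\overline G$ and $u\le v$ on $\partial G$, then $u\le v$ in $G$.
\item If $G$ is smooth, \eqref{Eqt} has a unique viscosity solution $w^\tau_G\in C(\overline G)$ vanishing on $\partial G$. If $\tau<1$, then $w^\tau_G\in C^\infty(G)$.
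\end{enumerate}
\end{proposition}

\begin{proof}
These results are stated in the literature for the function $w^{-(n-2)/2}$. For (1) see \cite{LNW} and \cite[Section 2]{GLN}. For (2) see \cite{GLN}. Smoothness holds because $(1,0,\dots,0)\in\Gamma^\tau$ when $\tau<1$; see also \cite{Guan,GSW}.
\end{proof}

Let $\Omega\ne\R^n$ be convex, and exhaust it by bounded smooth convex domains $\Omega_j\Subset\Omega_{j+1}$. By comparison, $w^\tau_{\Omega_j}$ increases to a limit $w^\tau$ that does not depend on the exhaustion. Comparison with \eqref{models} and the inclusion $\mathcal K_1\subset\mathcal K_\tau$ give
\begin{equation}\label{C0}
\tfrac12\operatorname{dist}(x,\partial\Omega)\le w^\tau(x)\le w^1(x)\le\operatorname{dist}(x,\partial\Omega).
\end{equation}
The solution in Theorem \ref{main1} is $w=w^1$. Suppose that $\Omega$ is bounded, $0\in\Omega$, and $\tilde w$ is any viscosity solution of \eqref{Eq}. Then comparison gives $t\tilde w(\cdot/t)\le w^1\le\tilde w$ for $t<1$, so $\tilde w=w^1$.

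We also need three standard lemmas.

\begin{lemma}\label{EK}
Consider smooth solutions of \eqref{Eqt}, with $\tau\in[\frac12,1]$, on a fixed open set. If $W[w]\ge0$ and $w$, $1/w$, $Dw$, $W[w]$ are uniformly bounded, then all derivatives of $w$ are locally uniformly bounded.
\end{lemma}

\begin{proof}
The matrix $W[w]_\tau$ stays in a compact subset of $\Gamma_k$. Hence the Evans--Krylov and Schauder estimates apply \cite[Chapter 17]{GT}.
\end{proof}

\begin{lemma}[see \cite{And}]\label{second}
At a diagonal matrix with eigenvalues $\lambda_i$, for every symmetric matrix $E$,
\[
F''(E,E)=\sum_{i,j}f_{ij}E_{ii}E_{jj}+\sum_{p\ne q}\frac{f_p-f_q}{\lambda_p-\lambda_q}E_{pq}^2 .
\]
The quotient is understood as a limit when $\lambda_p=\lambda_q$.
\end{lemma}

\begin{lemma}[{\cite[Lemma 5]{BCD}}]\label{BCD}
Let $(a_{ij})$ be a smooth symmetric $m\times m$ matrix function, diagonal at $x_0$ with entries $a_1\ge\dots\ge a_m$. Suppose that a smooth function $\varphi$ touches its smallest eigenvalue from below at $x_0$. Then, at $x_0$,
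\[
a_{ijl}=\varphi_l\delta_{ij}\ \ \text{if }a_i=a_j=a_m,\qquad
\varphi_{ll}\le a_{mmll}-2\sum_{a_p>a_m}\frac{a_{mpl}^2}{a_p-a_m}.
\]
\end{lemma}

\section{A concavity inequality at the smallest eigenvalue}

\begin{proof}[\textbf{Proof of Lemma \ref{key}}]
Put $\lambda_i(t)=\lambda_ie^{t\xi_i/\lambda_i}$ if $\lambda_i>0$, and $\lambda_i(t)=0$ otherwise. Then $f^k(\lambda(t))$ is a sum of exponentials with nonnegative coefficients, so $\ln f(\lambda(t))$ is convex in $t$. Its second derivative at $t=0$ gives
\begin{equation}\label{logc}
\sum_{i,j}f_{ij}\xi_i\xi_j+\sum_{\lambda_i>0}\frac{f_i\xi_i^2}{\lambda_i}\ge\frac1f\Big(\sum_if_i\xi_i\Big)^2\ge0.
\end{equation}
For $p\in\mathcal I$ we have $f_p\ge0$ and $2/(\lambda_p-\lambda_m)\ge1/\lambda_p$. This proves \eqref{Q}.
\end{proof}

For the same reason, $\ln f(e^{y_1},\dots,e^{y_n})$ is a symmetric convex function of $y$. Hence $(\lambda_pf_p-\lambda_qf_q)(\lambda_p-\lambda_q)\ge0$. Under the hypotheses of Lemma \ref{key}, it follows that for $p\ne q$ and $\lambda_p>0$,
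\begin{equation}\label{off}
\frac{f_p-f_q}{\lambda_p-\lambda_q}+\frac{f_q}{\lambda_p}
=\frac{\lambda_pf_p-\lambda_qf_q}{\lambda_p(\lambda_p-\lambda_q)}\ge0 .
\end{equation}

\begin{lemma}\label{inv}
For $s\ge0$, the function $R\mapsto F(sI+R^{-1})$ is convex on positive definite matrices.
\end{lemma}

\begin{proof}
Let $sI+R^{-1}$ be diagonal with entries $\lambda_i$, and put $E=R^{-1}SR^{-1}$. The second derivative in the direction $S$ equals
\[
F''(E,E)+2\sum_{p,q}\frac{f_qE_{pq}^2}{\lambda_p-s}.
\]
This is nonnegative by Lemma \ref{second}, \eqref{logc} and \eqref{off}.
\end{proof}

\begin{proposition}\label{concave}
Let $\Omega$ be as in \eqref{split}. For $\tau<1$, the function $w^\tau$ is a smooth concave solution of \eqref{Eqt}. It depends only on $x_1,\dots,x_m$ and satisfies $|Dw^\tau|\le1$. As $\tau\to1$, $w^\tau\to w^1$ locally uniformly.
\end{proposition}

\begin{proof}
First let $G\ni0$ be bounded, smooth and convex, and put $u=w^\tau_G$. Let $\hat u$ be the concave envelope of $u$ on $\overline G$. For $r>1$, the solution $v=ru(\cdot/r)$ is smooth and positive on $\overline G$. We claim that $\hat u\le v$.

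The convex hull of the graph of $u$ is compact, so $\theta=\max\hat u/v>0$ is attained at some $z$. Write
\[
z=\sum t_ix_i,\qquad \hat u(z)=\sum t_iu(x_i),\qquad t_i>0,\quad\sum t_i=1 .
\]
At least one $x_i$ lies in $G$, so $z\in G$. Below, $\sum'$ denotes the sum over those $x_i$ that lie in $G$.

An affine function supporting $\hat u$ at $z$ touches $u$ from above at every $x_i$. Let $p$ be its gradient. For $x_i\in G$ we then have $Du(x_i)=p$ and $D^2u(x_i)\le0$. Put $\psi=\theta v$. For small vectors $\zeta_i$,
\[
\psi\Big(z+{\sum}'t_i\zeta_i\Big)\ge{\sum}'t_iu(x_i+\zeta_i),
\]
with equality when all $\zeta_i=0$. Hence $D\psi(z)=p$ and, with $\zeta=\sum't_i\zeta_i$,
\begin{equation}\label{env}
-D^2\psi(z)(\zeta,\zeta)\le-{\sum}'t_iD^2u(x_i)(\zeta_i,\zeta_i).
\end{equation}
For $\varepsilon>0$ set
\[
B_i=\varepsilon I-2u(x_i)D^2u(x_i),\qquad\alpha_i=\frac{t_iu(x_i)}{\psi(z)},\qquad B=\Big({\sum}'\alpha_iB_i^{-1}\Big)^{-1}.
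\]
Note that $\sum'\alpha_i=1$. Given $\zeta$, take $\zeta_i=\frac{u(x_i)}{\psi(z)}B_i^{-1}B\zeta$ in \eqref{env}. This yields $-2\psi D^2\psi\le B$ at $z$. By ellipticity and Lemma \ref{inv},
\[
\theta^2=F(W[\psi](z))\le F(|p|^2I+B)\le{\sum}'\alpha_iF\big(W[u](x_i)+\varepsilon I\big).
\]
Letting $\varepsilon\to0$ gives $\theta\le1$, which is the claim. Letting $r\to1$ shows that $u$ is concave.

Now $W[u]\ge|Du|^2I$, so $|Du|\le1$. By Proposition \ref{sigma}(1), also $W[u]\le\frac n{1-\tau}I$. Lemma \ref{EK}, applied to $w^\tau_{\Omega_j}$, shows that $w^\tau$ is a smooth concave solution. A positive concave function is constant on each line in its domain, so $w^\tau$ depends only on $x_1,\dots,x_m$.

Finally, by \eqref{C0} and the gradient bound, every sequence $\tau\to1$ has a subsequence along which $w^\tau$ converges locally uniformly. The limit $w_*$ satisfies $0<w_*\le w^1$ and is a viscosity solution for $\tau=1$. Comparison gives $w^1_{\Omega_j}\le w_*$ for all $j$, so $w_*=w^1$.
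\end{proof}

\section{Pogorelov type $C^2$ estimates on convex domains}

In this section we regard the solutions as functions on $D\subset\R^m$, while $W[w]$ remains an $n\times n$ matrix. We write $a_{ij}=-w_{ij}$ and let $\mu$ be the smallest eigenvalue of $(a_{ij})_{i,j\le m}$.

\begin{lemma}\label{diff}
Let $w=w(x_1,\dots,x_m)$ be a smooth solution of \eqref{Eqt} with $D^2w\le0$ on a connected open set $U\subset\R^m$, where $\tau\in[\frac12,1]$.
\begin{enumerate}
\item[(i)] If a smooth function $\varphi$ touches $\mu$ from below at a point where $\mu>0$, then at that point
\begin{equation}\label{main-ineq}
\begin{split}
2wF^{ij}\varphi_{ij}\le{}&2\varphi F^{ij}a_{ij}\\
&+\cF\Big(10|Dw||D\varphi|+\frac{4|Dw|^2\varphi}{w}+\frac{2w|D\varphi|^2}{\varphi}+4\varphi^2\Big).
\end{split}
\end{equation}
\item[(ii)] Either $\mu>0$ in $U$ or $\mu\equiv0$ in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
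Let $\varphi$ touch $\mu$ from below at $x_0$, where for now $\mu(x_0)\ge0$. We compute at $x_0$. After a rotation of $\R^m$, the matrix $(a_{ij})$ is diagonal, with $a_1\ge\dots\ge a_m=\varphi$ and $a_i=0$ for $i>m$. Put $s=|Dw|^2$. Then $W=W[w]=sI+2w(a_{ij})$ has eigenvalues $\lambda_i=s+2wa_i$. Let
\[
\mathcal I=\{p:a_p>a_m\},\qquad\mathcal J=\{i\le m:a_i=a_m\}.
\]
By Lemma \ref{BCD},
\[
s_m=-2w_m\varphi,\qquad s_{mm}=2\varphi^2-2Dw\cdot D\varphi.
\]
Let $E=\partial_mW$ and $\xi_i=E_{ii}$. Then $E_{ij}=2wa_{ijm}$ for $i\ne j$, and
\begin{equation}\label{xi}
\xi_i=\begin{cases}
2w_m(a_i-\varphi)+2wa_{iim},&i\in\mathcal I,\\
2w\varphi_m,&i\in\mathcal J,\\
-2w_m\varphi,&i>m.
\end{cases}
\end{equation}
Differentiating \eqref{Eqt} once and twice in $x_m$, we get $\sum f_i\xi_i=0$ and
\[
\sum_if_i\big(s_{mm}-2\varphi a_i+4w_ma_{iim}+2wa_{mmii}\big)+F''(E,E)=0.
\]
Together with Lemma \ref{BCD}, the second identity gives
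\begin{equation}\label{step1}
\begin{split}
2wF^{ij}\varphi_{ij}\le{}&-\cF s_{mm}+2\varphi\sum_if_ia_i-4w_m\sum_if_ia_{iim}\\
&-F''(E,E)-4w\sum_{p\in\mathcal I}\sum_{l\le m}\frac{f_la_{mpl}^2}{a_p-\varphi}.
\end{split}
\end{equation}

We first discard the off-diagonal terms in the second line. For $i\ne j$, we have $E_{ij}=0$ if one index exceeds $m$ or if both lie in $\mathcal J$. An ordered pair $p\ne q$ in $\mathcal I$ contributes
\[
-\Big(\frac{f_p-f_q}{\lambda_p-\lambda_q}+\frac{2f_q}{\lambda_p-\lambda_m}\Big)E_{pq}^2,
\]
which is nonpositive by \eqref{off}. A pair $p\in\mathcal I$, $l\in\mathcal J$ contributes
\[
-\frac{2(f_p-f_l)+2f_l}{\lambda_p-\lambda_m}E_{pl}^2\le0.
\]

For the diagonal terms with $p\in\mathcal I$, use \eqref{xi} and $\lambda_p-\lambda_m=2w(a_p-\varphi)$ to write
\[
4w_ma_{ppm}+\frac{4wa_{ppm}^2}{a_p-\varphi}=\frac{2\xi_p^2}{\lambda_p-\lambda_m}-\frac{2w_m}{w}\xi_p .
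\]
The part that is linear in $\xi_p$ is controlled by $\sum f_i\xi_i=0$:
\[
\sum_{p\in\mathcal I}f_p\xi_p=-2w\varphi_m\sum_{i\in\mathcal J}f_i+2w_m\varphi\sum_{i>m}f_i .
\]
With $Q$ as in \eqref{Q}, inequality \eqref{step1} becomes
\begin{equation}\label{step2}
\begin{split}
2wF^{ij}\varphi_{ij}&\le2\varphi F^{ij}a_{ij}-Q(\xi)-\cF s_{mm}\\
&\qquad-8w_m\varphi_m\sum_{i\in\mathcal J}f_i+\frac{4w_m^2\varphi}w\sum_{i>m}f_i\\
&\le2\varphi F^{ij}a_{ij}-Q(\xi)+\cF\Big(10|Dw||D\varphi|+\frac{4|Dw|^2\varphi}w\Big).
\end{split}
\end{equation}

(i) For $i\in\mathcal J$ we have $\lambda_i\ge2w\varphi>0$. For $i>m$ we have $\xi_i^2\le4\varphi^2s=4\varphi^2\lambda_i$. So Lemma \ref{key} applies and gives
\[
-Q(\xi)\le\cF\Big(\frac{2w|D\varphi|^2}{\varphi}+4\varphi^2\Big).
\]
This proves \eqref{main-ineq}.

(ii) Let $\xi'$ agree with $\xi$ on $\mathcal I$ and vanish elsewhere. Lemma \ref{key} gives $Q(\xi')\ge0$. The difference $Q(\xi)-Q(\xi')$ involves only the terms with $f_{ij}$. Hence, by \eqref{xi},
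\[
-Q(\xi)\le C|\xi-\xi'|\le C(\varphi+|D\varphi|).
\]
Here $C$ depends on $w$, but it is locally bounded in $U$ and independent of $\varphi$. By \eqref{step2}, the continuous function $\mu\ge0$ locally satisfies $F^{ij}\mu_{ij}\le C(\mu+|D\mu|)$ in the viscosity sense. The strong maximum principle gives (ii).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main1}}]
By Proposition \ref{concave}, $w$ is concave and depends only on $x_1,\dots,x_m$.

\medskip
\noindent\emph{Step 1. The estimate \eqref{Pog}.}
Let $\tau<1$. All eigenvalues of $W[w^\tau]$ are at least $|Dw^\tau|^2$, and the largest is at least $2w^\tau\|D^2w^\tau\|$. Proposition \ref{sigma}(1) therefore gives
\[
\tbinom{n-1}{k-1}\,2w^\tau\|D^2w^\tau\|\,|Dw^\tau|^{2k-2}\le\tau^{-k}\tbinom nk .
\]
So the vector fields $|Dw^\tau|^{2k-2}Dw^\tau$ are locally Lipschitz, uniformly in $\tau$. It follows that $w^\tau$ is locally bounded in $C^{1,\frac1{2k-1}}$. Hence $w\in C^{1,\frac1{2k-1}}_{\rm loc}$ and $w^\tau\to w$ in $C^1_{\rm loc}$. Let
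\[
Z=\{x\in D:Dw(x)=0\}.
\]
This is the set of maximum points of $w$. It is convex and closed in $\R^m$, and it may be empty. By Lemma \ref{EK}, $w^\tau\to w$ in $C^\infty_{\rm loc}(D\setminus Z)$. This proves \eqref{Pog}.

\medskip
\noindent\emph{Step 2. $D$ is bounded and $m<k$.}
Here $Z\ne\emptyset$. If $w$ were $C^2$, it would be a classical solution. But at a point of $Z$ the matrix $W[w]=-2wD^2w$ has rank at most $m<k$, so $\sigma_k(W[w])=0$. Thus $w\notin C^2$.

\medskip
\noindent\emph{Step 3. $D$ is bounded and $m\ge k$.}
After a dilation, $\max w=1$. Choose $R\ge1$ with $D\subset B_R$. Let $\mu$ and $\mu^\tau$ be the smallest eigenvalues defined above, for $w$ and $w^\tau$ respectively.

We first show that
\begin{equation}\label{pos}
\mu>0\ \text{ in }D\setminus Z,\qquad \mu^\tau>0\ \text{ in }D\quad(\tau<1).
\end{equation}
Fix $y\in D\setminus Z$. For small $\varepsilon>0$, the function $w+\varepsilon|x-y|^2$ attains its maximum over $\overline D$ at an interior point $\bar x$. Since $Dw(\bar x)=-2\varepsilon(\bar x-y)$, we have $\bar x\notin Z$, and so $\mu(\bar x)\ge2\varepsilon$. The set $D\setminus Z$ is connected, because $Z$ is compact and convex and $m\ge2$. Lemma \ref{diff}(ii) gives the first part of \eqref{pos}. The second part follows in the same way, since $w^\tau$ is smooth in all of $D$.

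Let $\gamma=c_0/(80R^2)$. Since $w\in C^1$, we can choose $\delta\in(0,\frac14)$ so that $|Dw|<\gamma$ on the closure of
\[
N=\{w>1-\delta\}\Subset D.
\]
For $\tau$ close to $1$ we then have
\begin{equation}\label{onN}
\tfrac12\le w^\tau\le1,\quad|Dw^\tau|\le\gamma\quad\text{on }\overline N,\qquad \mu^\tau\ge c>0\quad\text{on }\partial N.
\end{equation}
Here and below, $c$ is independent of $\tau$. Write $u=w^\tau$ and consider on $\overline N$ the test function
\[
P=\ln\mu^\tau+\ln u-\gamma|x|^2,\qquad|x|^2=x_1^2+\dots+x_m^2 .
\]
Suppose that $P$ attains its minimum at an interior point $x_0$. Then $\varphi=e^{P(x_0)+\gamma|x|^2}/u$ touches $\mu^\tau$ from below at $x_0$. By \eqref{onN},
\[
|D\varphi|\le(2\gamma R+2\gamma)\varphi\le4R\gamma\varphi .
\]
Since $m\ge k$, Proposition \ref{sigma}(2) gives $\sum_{i\le m}F^{ii}\ge c_0\cF$. Thus, with $a_{ij}=-u_{ij}$,
\[
\frac{F^{ij}\varphi_{ij}}{\varphi}\ge F^{ij}(\ln\varphi)_{ij}\ge2\gamma c_0\cF+\frac{F^{ij}a_{ij}}{u}.
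\]
Insert this into \eqref{main-ineq}. The terms $F^{ij}a_{ij}$ cancel. Dividing by $\cF\varphi$, we obtain
\[
2c_0\gamma\le40R\gamma^2+8\gamma^2+32R^2\gamma^2+4\varphi\le c_0\gamma+4\varphi .
\]
So $\mu^\tau(x_0)\ge c_0\gamma/4$. If instead the minimum of $P$ lies on $\partial N$, we use the last bound in \eqref{onN}. In both cases $P$ is bounded below independently of $\tau$, and therefore
\begin{equation}\label{lower}
\mu^\tau\ge c>0\quad\text{on }N.
\end{equation}

The eigenvalues of $W[w^\tau]$ on $N$ now satisfy $\lambda_k\ge\lambda_m\ge c$. By Proposition \ref{sigma}(1),
\[
c^{k-1}\lambda_1\le\sigma_k(\lambda)\le2^k\tbinom nk .
\]
Lemma \ref{EK} shows that $w$ is smooth in $N$, and hence in $D$. By \eqref{pos} and \eqref{lower}, $\mu>0$ in $D$. When $m=n$, this says that $D^2w<0$.

\medskip
\noindent\emph{Step 4. $D$ is unbounded.}
We show that $Z=\emptyset$, so that $w$ is smooth by Step 1.

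The recession cone $\mathcal C$ of $D$ is closed, nontrivial and contains no line. Hence the convex hull of the unit vectors in $\mathcal C$ does not contain $0$. Let $e$ be its point nearest to $0$. Then $e\in\mathcal C$, and $e\cdot y>0$ for all $y\in\mathcal C\setminus\{0\}$. In particular, each set $\overline D\cap\{x\cdot e\le t\}$ is compact.

A positive concave function is nondecreasing along rays in its domain. Therefore
\[
h:=e\cdot Dw\ge0,\qquad h^\tau:=e\cdot Dw^\tau\ge0 .
\]
Up to a constant factor, the linearization of \eqref{Eqt} at a smooth concave solution $u$ is
\[
L\phi=uF^{ij}\phi_{ij}-\cF\,Du\cdot D\phi+(F^{ij}u_{ij})\phi .
\]
Its zero order coefficient is nonpositive. By M\"obius invariance,
\begin{equation}\label{Jac}
L\Big(Y\cdot Du-\frac{\operatorname{div}Y}{n}\,u\Big)=0
\end{equation}
for every conformal Killing field $Y$ of $\R^n$.

We claim that $h>0$ in $D\setminus Z$. Suppose that $h(x)=0$ at some $x\in D\setminus Z$. By \eqref{Jac} with $Y=e$ and the strong maximum principle, $h$ vanishes on the component of $D\setminus Z$ containing $x$. Then $w(x-te)=w(x)<\sup w$ for $t\ge0$, as long as $x-te\in D$. This ray meets $\partial D$, since $D$ contains no line. As $w=0$ on $\partial D$, this is a contradiction.

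Now suppose that $x_0\in Z$. Translate so that $x_0\cdot e<0$. Choose a bounded open set $N\Subset D$ containing the compact set $Z\cap\{x\cdot e\le0\}$. On $D$ define
\[
\psi=2(x\cdot e)(x\cdot Dw-w)-|x|^2h ,
\]
and define $\psi^\tau$ in the same way from $w^\tau$. Write points of $\R^n$ as $X=(x,x'')$, and apply \eqref{Jac} with $u=w^\tau$ and $Y=2(X\cdot e)X-|X|^2e$. This gives $L(\psi^\tau-|x''|^2h^\tau)=0$. At $x''=0$ we obtain
\[
L\psi^\tau=2w^\tau h^\tau\sum_{i>m}F^{ii}\ge0 .
\]

On $Z$ we have $\psi=-2(x\cdot e)w$. So $\psi(x_0)>0$, and $\psi<0$ on $Z\cap\partial N$. Thus $h>0$ on the compact set $\partial N\cap\{\psi\ge0\}$, and there is $\varepsilon>0$ with $h-\varepsilon\psi>0$ on $\partial N$. By $C^1$ convergence, $h^\tau-\varepsilon\psi^\tau>0$ on $\partial N$ for $\tau$ close to $1$. Since $L(h^\tau-\varepsilon\psi^\tau)\le0$, the maximum principle gives $h^\tau\ge\varepsilon\psi^\tau$ in $N$. In the limit,
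\[
0=h(x_0)\ge\varepsilon\psi(x_0)>0,
\]
which is absurd. Hence $Z=\emptyset$.

\medskip
In the cases of Steps 3 and 4, $w$ is a smooth solution of an analytic elliptic equation. It is therefore real analytic \cite{Morrey}.
\end{proof}

\section{A nonexistence theorem on closed manifolds}

We now prove Theorem \ref{main2}. At a critical point of an admissible $C^2$ function, the Hessian has at least two negative eigenvalues. We show that this is impossible for a solution on a thin biconcave lens, and we place such a lens inside a closed hyperbolic manifold.

For a metric $g$ put $W_g=-2g^{-1}A_g$. Under a conformal change $g=v^{-2}\hat g$,
\begin{equation}\label{change}
W_g=|dv|^2_{\hat g}\,I-2v\,\hat g^{-1}\nabla^2_{\hat g}v+v^2W_{\hat g}.
\end{equation}
Write $x=(x',x_n)\in\R^{n-1}\times\R$. Let $\eta=\frac1{200}$ and, for $0<\varepsilon\le\frac12$, set
\[
y(x)=\Big(x',\frac{x_n}{\varepsilon(\eta+|x'|^2)}\Big),\qquad\rho=1-|y|^2,\qquad\Lambda=\{\rho>0\}.
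\]
The map $y$ is a diffeomorphism of $\R^n$ that takes the lens $\Lambda$ to the unit ball.

\begin{lemma}\label{lens}
If $\varepsilon$ is small, then $W[\rho]>0$ on $\overline\Lambda$.
\end{lemma}

\begin{proof}
Put $b=(\eta+|x'|^2)^{-2}$ and $t=x_n/\varepsilon$, so that $\rho=1-|x'|^2-bt^2$. For $\zeta=(\zeta',\zeta_n)$ we have on $\overline\Lambda$
\[
\begin{split}
-D^2\rho(\zeta,\zeta)&=2|\zeta'|^2+\frac{2b}{\varepsilon^2}\zeta_n^2+\frac{4t}{\varepsilon}\zeta_n\,Db\cdot\zeta'+t^2D^2b(\zeta',\zeta')\\
&\ge(2-Ct^2)|\zeta'|^2+\frac b{\varepsilon^2}\zeta_n^2,
\end{split}
\]
with $C$ independent of $\varepsilon$. For small $\varepsilon$ we have $b/\varepsilon^2\ge2$ and $|D\rho|^2\ge4b^2t^2/\varepsilon^2\ge4Ct^2$. Since $0\le\rho\le1$, it follows that
\[
W[\rho]\ge\big(\tfrac12|D\rho|^2+4\rho\big)I .
\]
This is positive definite, because $D\rho\ne0$ on $\partial\Lambda$.
\end{proof}

Fix such an $\varepsilon$.

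\begin{lemma}\label{glue}
There is $c_1>0$ with the following property. For every sufficiently small $\delta>0$ there is a smooth closed connected manifold $(M,g_0)$ with $W_{g_0}\ge c_1I$ that contains an isometric copy of $\big(\{\rho\ge\delta\},\rho^{-2}|dx|^2\big)$.
\end{lemma}

\begin{proof}
Let $\chi_0:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. On $\Lambda$ put
\[
\chi=\chi_0\Big(\frac{\ln\rho}{\ln\delta}\Big),\qquad\hat g=(1-\chi)|dx|^2+4\chi|dy|^2,\qquad g_0=\rho^{-2}\hat g .
\]
On $\{\rho\ge\delta\}$ we have $g_0=\rho^{-2}|dx|^2$, and Lemma \ref{lens} applies.

On $\{\rho\le\delta\}$ the metric $\hat g$ is equivalent to $|dx|^2$, uniformly in $\delta$, and
\[
\rho|D\hat g|+\rho^2|D^2\hat g|\le\frac{C}{|\ln\delta|}.
\]
By \eqref{change}, $W_{g_0}=|d\rho|^2_{\hat g}I+O(1/|\ln\delta|)$ there. Since $|d\rho|_{\hat g}$ is uniformly bounded below near $\partial\Lambda$, we get $W_{g_0}\ge c_1I$ on $\Lambda$, with $c_1\in(0,1]$ independent of small $\delta$.

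On $\{\rho\le\delta^2\}$, the metric $g_0$ is the Poincar\'e metric $4|dy|^2/(1-|y|^2)^2$. Closed hyperbolic $n$-manifolds exist \cite{Borel}, and their fundamental groups are residually finite. So they have finite covers of arbitrarily large injectivity radius. Choose one that contains an isometric copy of the hyperbolic ball $\{1-|y|^2>\delta^3\}$, and replace the metric on that ball by $g_0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main2}}]
Take $(M,g_0)$ from Lemma \ref{glue}. The number $\delta<\frac12$ will be fixed below, independently of $k$. Suppose that $g=v^{-2}g_0$, with $0<v\in C^2(M)$, has $\sigma_k(W_g)$ constant for some $2\le k\le n$.

At a maximum point of $v$, \eqref{change} gives $W_g\ge c_1v^2I$. So the constant is positive, and $W_g\in\Gamma_k$ on all of $M$ by connectedness. After scaling, $\sigma_k(W_g)=\binom nk$. The same inequality then gives $v\le c_1^{-1/2}$.

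Let $U=\{\rho>\delta\}$ and $w=v\rho\in C^2(\overline U)$. Then $g=w^{-2}|dx|^2$ on $\overline U$. Thus $w$ solves \eqref{Eqt} with $\tau=1$, and
\begin{equation}\label{bdry}
w\le c_1^{-1/2}\delta\quad\text{on }\partial U.
\end{equation}
Consider the disc $\Delta$, its boundary sphere $\Sigma$, and the axis $\ell$:
\[
\Delta=\{|x'|\le\tfrac12,\ x_n=0\},\quad\Sigma=\{|x'|=\tfrac12,\ x_n=0\},\quad\ell=\overline U\cap\{x'=0\}.
\]

\emph{Lower bounds.} Comparison with the solutions \eqref{models} on balls inside $U$ gives $w\ge\frac12\operatorname{dist}(\cdot,\partial U)$. Since $\rho\ge\frac34$ on $\Delta$, there is $c_2>0$, independent of $\delta$, with
\begin{equation}\label{disc}
w\ge c_2\quad\text{on }\Delta.
\end{equation}
On a ball of radius $\varepsilon/20$ centered on $\Sigma$, we have $0.45\le|x'|\le0.55$ and $|y_n|\le\frac14$. So $\rho>\frac12$ there, and the ball lies in $U$. Hence
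\begin{equation}\label{ring}
w\ge\varepsilon/40\quad\text{on }\Sigma.
\end{equation}

\emph{Upper bound.} Let $z=(0,1+2\varepsilon\eta)$. On the closed unit ball centered at $z$,
\[
x_n\ge2\varepsilon\eta+\tfrac12|x'|^2>\varepsilon(\eta+|x'|^2).
\]
So this ball misses $\overline\Lambda$, and the solution $\psi=\frac12(|x-z|^2-1)$ is positive on $\overline\Lambda$. We now fix $\delta$ so small that
\[
c_1^{-1/2}\delta<\min\Big\{c_2,\ \min_{\overline\Lambda}\psi\Big\}.
\]
By \eqref{bdry} and comparison, $w\le\psi$ in $U$. On $\ell$ we have $|x-z|\le1+3\varepsilon\eta$. Therefore
\begin{equation}\label{axis}
w\le4\varepsilon\eta=\varepsilon/50\quad\text{on }\ell.
\end{equation}

\emph{The contradiction.} Approximate $w$ in $C^2(\overline U)$ by a smooth positive Morse function $u$, so closely that $W[u]\in\Gamma_k$ on $\overline U$. At a critical point of $u$ we have $-2uD^2u=W[u]\in\Gamma_2$. A vector in $\Gamma_2$ has at least two positive entries. So every critical point of $u$ has index at least two.

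By \eqref{bdry}--\eqref{axis}, if the approximation is close enough, there are regular values $\alpha<\beta$ of $u$ with
\[
\max_{\partial U}u<\alpha<\min_\Delta u,\qquad\max_\ell u<\beta<\min_\Sigma u .
\]
The set $\{\alpha\le u\le\beta\}$ is a compact subset of $U$. By Morse theory \cite[\S3]{Milnor}, $\{u\le\beta\}$ is obtained from $\{u\le\alpha\}$, up to homotopy, by attaching cells of dimension at least two.

The path $\ell$ lies in $\{u\le\beta\}$, and its endpoints lie in $\{u\le\alpha\}$. It is therefore homotopic, within $\{u\le\beta\}$ and with fixed endpoints, to a path in $\{u\le\alpha\}$. This homotopy avoids $\Sigma=\partial\Delta$, so it preserves the intersection number with $\Delta$ modulo $2$. But $\ell$ crosses $\Delta$ exactly once, transversally, while a path in $\{u\le\alpha\}$ does not meet $\Delta$. This contradiction proves the theorem.
\end{proof}

\begin{thebibliography}{99}

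\bibitem{ALL} O. Alvarez, J.-M. Lasry and P.-L. Lions, \emph{Convex viscosity solutions and state constraints}, J. Math. Pures Appl. 76 (1997).

\bibitem{And} B. Andrews, \emph{Pinching estimates and motion of hypersurfaces by curvature functions}, J. Reine Angew. Math. 608 (2007).

\bibitem{BG} B. Bian and P. Guan, \emph{A microscopic convexity principle for nonlinear partial differential equations}, Invent. Math. 177 (2009).

\bibitem{Borel} A. Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology 2 (1963).

\bibitem{BCD} S. Brendle, K. Choi and P. Daskalopoulos, \emph{Asymptotic behavior of flows by powers of the Gaussian curvature}, Acta Math. 219 (2017).

\bibitem{BIS} P. Bryan, M. N. Ivaki and J. Scheuer, \emph{Constant rank theorems for curvature problems via a viscosity approach}, Calc. Var. Partial Differential Equations 62 (2023).

\bibitem{C-G-M} L. Caffarelli, P. Guan and X.-N. Ma, \emph{A constant rank theorem for solutions of fully nonlinear elliptic equations}, Comm. Pure Appl. Math. 60 (2007).

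\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. 155 (1985).

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{GLN} M. d. M. Gonz\'alez, Y. Y. Li and L. Nguyen, \emph{Existence and uniqueness to a fully nonlinear version of the Loewner--Nirenberg problem}, Commun. Math. Stat. 6 (2018).

\bibitem{Guan} B. Guan, \emph{Complete conformal metrics of negative Ricci curvature on compact manifolds with boundary}, Int. Math. Res. Not. (2008).

\bibitem{GSW} M. Gursky, J. Streets and M. Warren, \emph{Existence of complete conformal metrics of negative Ricci curvature on manifolds with boundary}, Calc. Var. Partial Differential Equations 41 (2011).

\bibitem{GV} M. Gursky and J. Viaclovsky, \emph{Fully nonlinear equations on Riemannian manifolds with negative curvature}, Indiana Univ. Math. J. 52 (2003).

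\bibitem{HS} Q. Han and W. Shen, \emph{On the negativity of Ricci curvatures of complete conformal metrics}, Peking Math. J. 4 (2021).

\bibitem{LN} Y. Y. Li and L. Nguyen, \emph{Solutions to the $\sigma_k$-Loewner--Nirenberg problem on annuli are locally Lipschitz and not differentiable}, J. Math. Study 54 (2021).

\bibitem{LNW} Y. Y. Li, L. Nguyen and B. Wang, \emph{Comparison principles and Lipschitz regularity for some nonlinear degenerate elliptic equations}, Calc. Var. Partial Differential Equations 57 (2018).

\bibitem{LNX} Y. Y. Li, L. Nguyen and J. Xiong, \emph{Regularity of viscosity solutions of the $\sigma_k$-Loewner--Nirenberg problem}, Proc. Lond. Math. Soc. 127 (2023).

\bibitem{LN74} C. Loewner and L. Nirenberg, \emph{Partial differential equations invariant under conformal or projective transformations}, in: Contributions to Analysis, Academic Press, 1974.

\bibitem{LT} S. Lu and Y.-L. Tsai, \emph{A simple proof of curvature estimate for the $n-1$ Hessian equation}, preprint, 2024.

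\bibitem{MP} R. Mazzeo and F. Pacard, \emph{Poincar\'e--Einstein metrics and the Schouten tensor}, Pacific J. Math. 212 (2003).

\bibitem{Milnor} J. Milnor, \emph{Morse Theory}, Princeton University Press, 1963.

\bibitem{Morrey} C. B. Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations, I}, Amer. J. Math. 80 (1958).

\bibitem{RW} C. Ren and Z. Wang, \emph{On the curvature estimates for Hessian equations}, Amer. J. Math. 141 (2019).

\bibitem{STW} W. Sheng, N. S. Trudinger and X.-J. Wang, \emph{The Yamabe problem for higher order curvatures}, J. Differential Geom. 77 (2007).

\bibitem{Tu} Q. Tu, \emph{Pogorelov type estimates for $(n-1)$-Hessian equations and related rigidity theorems}, arXiv preprint, 2024.

\bibitem{Urbas} J. Urbas, \emph{An expansion of convex hypersurfaces}, J. Differential Geom. 33 (1991).

\bibitem{Yan} J. Yan, \emph{Global curvature estimates for $\sigma_k$ curvature equations with $k\ge n/2$}, arXiv:2608.25665.

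\bibitem{Zhang} R. Zhang, \emph{$C^2$ estimates for $k$-Hessian equations and a rigidity theorem}, preprint, 2024.

\end{thebibliography}

\end{document}
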